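\documentclass[a4paper,conference]{IEEEtran}
\usepackage{amsmath,amssymb}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\km}{k_{\max}}
\newcommand{\nm}{n_{\max}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{Equilibration of controlled graph dynamics:\\ rapid mixing for all directed degree sequences and all joint degree matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the time that mobility-corrected edge swapping needs to reach its target measure. For every degree sequence, nondirected or directed, and every measure that is a product of positive link weights, this time is polynomial in the size of the graph and in the ratio of the largest to the smallest weight. With equal weights this proves the directed case of the Kannan--Tetali--Vempala conjecture. For nondirected graphs with an exactly prescribed joint degree matrix, and any number of degree classes, the relaxation time is at most six times the largest mobility. This last bound is optimal up to a constant factor.
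\end{abstract}

\section{Introduction}

A network is usually judged against random graphs that share its degrees, and often also its degree correlations. Such graphs are commonly produced by repeated edge swaps. Roberts, Annibale and Coolen \cite{RAC}, building on \cite{CDA,RC}, showed how the acceptance probability of a swap should depend on the mobility of a graph (its number of available moves) for the process to converge to a chosen measure. They treated nondirected graphs, directed graphs and ensembles with degree correlations. Their guarantee concerns infinite times. A run that is stopped too early still remembers its initial graph, so one also needs a bound on the time to equilibrium.

The Kannan--Tetali--Vempala conjecture \cite{KTV}, as formulated in \cite[Conjecture 1.1]{Unified}, states that for the flat measure this time is polynomial for all bipartite, nondirected and directed degree sequences. It was proved for regular sequences \cite{KTV,CDG,Gre}, for small maximum degree \cite{GS}, and for P-stable families \cite{Unified}, in which a small change of the degrees increases the number of graphs by at most a polynomial factor. Recent preprints settle the bipartite case (Fu, Qin and Wang \cite{FQW}) and the nondirected case (OpenAI \cite{OAI}). Both concern the flat measure, and neither covers directed graphs without self-interactions. These can be sampled in polynomial time through a reduction to the permanent \cite{JSV}, but the results on swap dynamics still restrict the degrees \cite{GS,Unified,ELNS}. Less is known when the degree correlations are fixed exactly, through a joint degree matrix \cite{SP}. The swaps that preserve this matrix are ergodic \cite{CDEM}. Rapid mixing has been shown on the subset of `balanced' graphs \cite{EMT}, and on the full set when there are two degree classes \cite{AK2}.

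In this paper we prove polynomial mixing for all directed degree sequences and for all joint degree matrices. To our knowledge, no polynomial-time sampler of any kind was known for the latter problem. For degree sequences, directed or not, we also allow non-uniform measures, including the correlated ensembles of \cite{RAC} with positive kernels.

\section{Equilibration of controlled Markov chains}

Our graphs have $N$ labelled nodes, $M$ links, and no self-links or multiple links. We identify a graph with its set of links. The largest degree, or in- or out-degree, is $\km$. A \emph{swap} replaces two links $ux,vy$ on four distinct nodes by two absent links $vx,uy$. For directed graphs we read $ux$ as $u\to x$, and we also allow the reversal of a directed triangle whose reversed links are absent \cite{Rao}.

Let $\Omega$ be a set of at least two graphs, with a positive target measure $p$. Write $\bc\sim\bc'$ if one allowed move connects $\bc$ and $\bc'$, and let the mobility $n(\bc)$ be the number of such $\bc'$. Its maximum obeys $\nm\le M^2$, since at most two moves remove a given pair of links. Put $a(\bc)=p(\bc)/n(\bc)$. The controlled chain $W$ of \cite{RAC} proposes a uniformly drawn available move $\bc\to\bc'$, and accepts it with probability $a(\bc')/[a(\bc)+a(\bc')]$. Thus
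\begin{equation}
p(\bc)W(\bc'|\bc)=\frac{a(\bc)a(\bc')}{a(\bc)+a(\bc')}
\ge\frac{\min\{p(\bc),p(\bc')\}}{2\nm}.
\label{eq:flux}
\end{equation}
Averages, variances and inner products refer to $p$, and sums over $\bc\sim\bc'$ run over unordered pairs. The chain is reversible. It has no negative eigenvalues, because
\[
\langle f,Wf\rangle=\sum_{\bc\sim\bc'}
\frac{[a(\bc)f(\bc)+a(\bc')f(\bc')]^2}{a(\bc)+a(\bc')}.
\]
We will prove inequalities of the form
\begin{equation}
\Var f\le K\,\cD(f)\quad\text{for all } f:\Omega\to\mathbb{R},
\label{eq:poincare}
\end{equation}
where
\[
\cD(f)=\sum_{\bc\sim\bc'}\min\{p(\bc),p(\bc')\}\,[f(\bc)-f(\bc')]^2 .
\]
By (\ref{eq:flux}), the relaxation time $\tau$ (the inverse spectral gap) then obeys $\tau\le 2K\nm$.

The measures that we study are
\begin{equation}
p(\bc)=\frac{w(\bc)}{Z},\quad w(\bc)=\prod_{e\in\bc}w_e,\quad 1\le w_e\le R.
\label{eq:measure}
\end{equation}
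Here $R=1$ gives the flat measure. From any initial graph, the total variation distance to $p$ after $t$ steps is at most $\frac12p_{\min}^{-1/2}e^{-t/\tau}$ \cite{LP}. Since $p_{\min}\ge(N^2R)^{-M}$, it is below $\epsilon$ once
\begin{equation}
t\ge 2K\nm\,[M\log(NR)+\log(1/\epsilon)].
\label{eq:time}
\end{equation}

\begin{theorem}\label{thm:degrees}
Let $\Omega$ consist of all nondirected graphs with given degrees, or of all directed graphs with given in- and out-degrees. For every measure (\ref{eq:measure}), inequality (\ref{eq:poincare}) holds with
\[
K=C\,R^5\km^4N^2M^2 ,
\]
where $C$ is an absolute constant.
\end{theorem}

For the second result, divide the nodes into classes such that the nodes of a class have the same prescribed degree. Prescribe also the number of links inside each class and between any two classes. When the classes are the degree classes, these numbers form the joint degree matrix. Only swaps $ux,vy\to vx,uy$ with $u,v$ in the same class are now allowed, and $n(\bc)$ counts only these. They preserve all the prescribed numbers.

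\begin{theorem}\label{thm:jdm}
Let $\Omega$ consist of all nondirected graphs that meet such a prescription, and let $p$ be flat. Then (\ref{eq:poincare}) holds with $K=3$. Hence $\tau\le6\nm\le6M^2$.
\end{theorem}

Mobilities can be found by inspecting all pairs of links, so each step takes polynomial time. For flat $p$, (\ref{eq:poincare}) also gives polynomial mixing of any lazy symmetric chain that executes each allowed move with at least inverse polynomial probability. This covers the usual switch chains, to which the conjecture refers.

\section{Rapid mixing for nondirected graphs with link weights}
\label{sec:nondirected}

We join any two graphs by paths and bound the load on each step \cite{Sin}. The paths come from pairings of links, as in \cite{CDG}. They pass through graphs with slightly wrong degrees \cite{JS}, which are then mapped back to $\Omega$, as in \cite{AK1}. Earlier arguments of this type assume stability in order to control the number of these intermediate graphs. We avoid that assumption by choosing the order in which links are changed. The order solves a `mountain climbing' problem, with the prescribed degree as height. Mountain climbing was used, with other height functions, for matchings in monotone graphs \cite{DJM} and for two-class joint degree matrices \cite{AK2}.

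\smallskip\noindent\emph{Graphs with a degree defect.}
For distinct nodes $u,x,v$, the \emph{shift} $(u,x,v)$ replaces a link $ux$ by an absent link $vx$. It moves one unit of degree from $u$ to $v$. Let $m_{uv}(\bg)$ be the number of shifts from $u$ to $v$ available in a graph $\bg$. Comparing the neighbours of $u$ and $v$ outside $\{u,v\}$ gives
\begin{equation}
m_{uv}(\bg)-m_{vu}(\bg)\ge k_u(\bg)-k_v(\bg)-1 ,
\label{eq:shifts}
\end{equation}
where $k_u(\bg)$ is the degree of $u$ in $\bg$. The term $-1$ is needed only in the next section.

Let $k_u$ be the prescribed degree of $u$. Let $\Omega_{uv}$ be the set of graphs in which $u$ has degree $k_u+1$, $v$ has degree $k_v-1$, and all other degrees are as prescribed. Put $\Omega_{uu}=\Omega$. Call a graph \emph{good} if it lies in some $\Omega_{uv}$ with $k_u\ge k_v$. We extend $w$ to all graphs by (\ref{eq:measure}), and additively to sets of graphs. The first lemma is a weighted form of the familiar fact that evening out two degrees cannot reduce the number of graphs.

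\begin{lemma}\label{lem:repair}
Let $u\ne v$ and $k_u\ge k_v$. Every graph in $\Omega_{uv}$ is one shift away from $\Omega$, and $w(\Omega_{uv})\le RZ$.
\end{lemma}
\begin{IEEEproof}
By (\ref{eq:shifts}), $m_{uv}(\bg)\ge1$ for $\bg\in\Omega_{uv}$. Divide the weight of $\bg$ equally among the $m_{uv}(\bg)$ graphs in $\Omega$ that these shifts produce. A graph $\bc\in\Omega$ receives a share from $m_{vu}(\bc)$ graphs $\bg$. Each has $w(\bg)\le Rw(\bc)$ and, by (\ref{eq:shifts}),
\[
m_{uv}(\bg)=m_{uv}(\bc)+1\ge m_{vu}(\bc).
\]
So $\bc$ receives at most $Rw(\bc)$.
\end{IEEEproof}

For each good $\bg$ fix a graph $\rho\bg\in\Omega$ at most one shift away, with $\rho\bg=\bg$ if $\bg\in\Omega$. We use the following form of the mountain climbing theorem.

\begin{lemma}\label{lem:climb}
Let $\phi(s,t)$ be a real function on the grid $\{0,\dots,\ell\}\times\{0,\dots,q\}$, with $\ell,q\ge1$. Suppose that $\phi\ge0$ on the sides $s=0$ and $t=q$, and $\phi\le0$ on the sides $t=0$ and $s=\ell$. Then there is a self-avoiding grid path from $(0,0)$ to $(\ell,q)$ on which $\phi\ge0$, and each step of which has an end that is equal or adjacent to a point with $\phi\le0$.
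\end{lemma}
\begin{IEEEproof}
Call a unit square positive if $\phi>0$ at its four corners. Take the grid edges on the sides $s=0$ and $t=q$, and add modulo two the boundaries of all positive squares. In the resulting edge set exactly $(0,0)$ and $(\ell,q)$ have odd degree, so it contains a path between them.

No positive square touches the other two sides. Hence each edge of the set either separates a positive square from a non-positive one, or lies on $s=0$ or $t=q$ and borders a non-positive square. In both cases $\phi\ge0$ at its ends, and it is a side of a square that has a corner with $\phi\le0$.
\end{IEEEproof}

\smallskip\noindent\emph{The paths.}
Take $X,Y\in\Omega$, with symmetric difference $D=X\triangle Y$. Each node $i$ meets equally many links of $X\setminus Y$ and of $Y\setminus X$, say $d_i\le\km$. A \emph{pairing} $\psi$ groups the links of $D$ at each node into pairs, one link of each kind. The number of pairings is $P(D)=\prod_id_i!$, which depends on $D$ only.

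Following the pairs splits $D$ into \emph{circuits}, that is, closed alternating walks without repeated links. We convert $X$ into $Y$ one circuit at a time, in the lexicographic order of their smallest links. Write a circuit as $u_0x_0u_1x_1\dots u_{L-1}x_{L-1}$, with $L\ge2$, indices modulo $L$, and
\begin{equation}
u_jx_j\in X\setminus Y,\qquad u_{j+1}x_j\in Y\setminus X .
\label{eq:circuit}
\end{equation}
Converting it means executing the $L$ shifts $(u_j,x_j,u_{j+1})$. They involve different links, so any subset of them can be executed.

Rotate the indices so that $k_{u_j}$ is smallest at $j=0$, and choose $q\in\{1,\dots,L-1\}$ at which it is largest. Put $\ell=L-q$. Let $\bg(s,t)$ be the graph in which all earlier circuits have been converted, and the shifts with $-s\le j<t$ have been executed. The degree changes telescope, so
\begin{equation}
\bg(s,t)\in\Omega_{uv},\qquad u=u_t,\quad v=u_{-s}.
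\label{eq:ends}
\end{equation}
Define the \emph{complement} $\bar\bg=\bg\triangle D$. Together, $\bg$ and $\bar\bg$ contain each link as often as $X$ and $Y$ do. Therefore
\begin{equation}
\bar\bg(s,t)\in\Omega_{vu},\qquad w(\bg)w(\bar\bg)=w(X)w(Y).
\label{eq:complement}
\end{equation}

The function $\phi(s,t)=k_{u_t}-k_{u_{-s}}$ meets the conditions of Lemma~\ref{lem:climb}, and we convert the circuit along the resulting path. All graphs on this path are good. Every step has an end, which we call its \emph{anchor}, such that the complement is good at that grid point or at an adjacent one. All remaining choices are made by a fixed rule.

A circuit takes at most $(\ell+1)(q+1)-1\le L^2$ steps, so the path from $X$ to $Y$ has at most $M^2$ steps. Along it $f(\rho\bg)$ goes from $f(X)$ to $f(Y)$. Write the variance as half the mean of $[f(X)-f(Y)]^2$ over independent $X,Y$. The Cauchy--Schwarz inequality, averaged over pairings, gives
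\begin{equation}
\Var f\le\frac{M^2}{2Z^2}\sum_{(\bg,\bg')}\Lambda(\bg,\bg')\,[f(\rho\bg)-f(\rho\bg')]^2 .
\label{eq:paths}
\end{equation}
The sum is over ordered pairs of good graphs one shift apart. The load $\Lambda(\bg,\bg')$ is the sum of $w(X)w(Y)/P(D)$ over those $(X,Y,\psi)$ whose path has a step with anchor $\bg$ and other end $\bg'$. No path uses a step twice.

\begin{lemma}\label{lem:load}
$\Lambda(\bg,\bg')\le20N\km^3R^2Z\,w(\bg)$.
\end{lemma}
\begin{IEEEproof}
We reconstruct $(X,Y,\psi)$ in four stages.

(i) There are at most two choices for the nodes $(u,v)$ in (\ref{eq:ends}). If $\bg\notin\Omega$, its degrees determine them. Otherwise $u=v$ is one of the two nodes whose degrees differ in $\bg$ and $\bg'$.

(ii) The complement $\bar\bg\in\Omega_{vu}$ is good, or arises from a good graph in some $\Omega_{vu'}$ by a shift from $u$ to $u'$, or from a good graph in some $\Omega_{v'u}$ by a shift from $v'$ to $v$. Each such graph admits at most $\km+1$ shifts of the stated kind. By Lemma~\ref{lem:repair}, the possible $\bar\bg$ have total weight at most
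\[
RZ+2N(\km+1)R^2Z\le5N\km R^2Z .
\]

(iii) Given $\bar\bg$ we know $D=\bg\triangle\bar\bg$. Colour its links red if they lie in $\bg$, and blue otherwise. If none or all of the shifts of the current circuit have been executed, every pair of $\psi$ is red--blue. Otherwise there are exactly two exceptions, at the ends of the executed segment: a red--red pair at $u$ and a blue--blue pair at $v$.

If $u\ne v$, the number of ways to pair the links at $u$ is $\binom{d_u+1}{2}(d_u-1)!\le\km\,d_u!$, and likewise at $v$. If $u=v$, it is at most $d_u!\,[1+d_u(d_u-1)/4]\le\km^2d_u!$. So there are at most $\km^2P(D)$ choices for $\psi$.

(iv) $D$ and $\psi$ determine the circuits and their order, and $\bg\triangle\bg'$ identifies the current circuit. The graph $X$ agrees with $\bar\bg$ on earlier circuits, and with $\bg$ on later circuits and outside $D$. On the current circuit it contains one of the two alternating halves. This leaves at most two choices for $X$, and $Y=X\triangle D$.

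Multiplying these bounds and using (\ref{eq:complement}) proves the lemma.
\end{IEEEproof}

\smallskip\noindent\emph{From shifts to swaps.}
Consider a term of (\ref{eq:paths}) for which $\bc=\rho\bg$ and $\bc'=\rho\bg'$ differ. The sequence $\bc,\bg,\bg',\bc'$ uses at most three shifts, each of which toggles two node pairs. So $\bc\triangle\bc'$ is a single circuit of four or six links.

With six links, the toggled pairs are those of the circuit, and $(\bc,\bc')$ arises from $O(1)$ pairs $(\bg,\bg')$. With four links, there may be two additional toggles of one node pair, which shares a node with the circuit. Then $(\bc,\bc')$ arises from $O(N)$ pairs $(\bg,\bg')$. All implied constants are absolute.

A circuit of four links is a swap. A circuit $y_0\dots y_5$ of six links has a \emph{chord}, by which we mean a pair $y_iy_{i+3}$ of distinct nodes that is not one of its links. Indeed, only opposite nodes of the circuit can coincide, and two such coincidences would repeat a link. If there is none, any opposite pair will do. If, say, $y_0=y_3$, take $y_1y_4$.

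The chord divides the circuit into two paths of three links, containing two links and one link of $\bc$ respectively. If the chord is absent from $\bc$, toggle it together with the first path, and then together with the second. If it is present, use the opposite order. This leads from $\bc$ to $\bc'$ by two swaps.

A given swap lies on $O(N\km)$ of these two-swap routes. To see this, note that the other swap of the route acts on one of its two graphs and toggles one of its four node pairs. In a given graph at most $2M$ swaps remove a given link, and at most $\km^2$ create one. Altogether, each move lies on the routes of $O(N\km)$ pairs $(\bg,\bg')$.

Finally, a graph on the route differs from $\bg$ in at most seven node pairs, and both have $M$ links. It therefore lacks at most three links of $\bg$, and has weight at least $w(\bg)/R^3$. Hence
\begin{equation}
\sum_{(\bg,\bg')}\frac{w(\bg)}{Z}[f(\rho\bg)-f(\rho\bg')]^2\le O(N\km R^3)\,\cD(f).
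\label{eq:compare}
\end{equation}
Together, (\ref{eq:paths}), Lemma~\ref{lem:load} and (\ref{eq:compare}) prove Theorem~\ref{thm:degrees} for nondirected graphs.

\section{Rapid mixing for directed graphs}

Now read $ux$ as $u\to x$ and $k_u$ as the out-degree, and require the prescribed in-degrees in every $\Omega_{uv}$. A shift changes the source of one link, so it preserves all in-degrees. Three points in the proof need attention.

First, counting out-neighbours outside $\{u,v\}$ gives
\[
m_{uv}(\bg)-m_{vu}(\bg)=k_u(\bg)-k_v(\bg)-g_{uv}+g_{vu},
\]
where $g_{uv}\in\{0,1\}$ indicates the link $u\to v$. This implies (\ref{eq:shifts}), so Lemma~\ref{lem:repair} holds.

Second, a pairing now treats the outgoing and the incoming links of $D$ at each node separately, and $P(D)$ has two factorials per node. The circuits again have the form (\ref{eq:circuit}). The two exceptional pairs in Lemma~\ref{lem:load} consist of outgoing links, and are counted as before. So (\ref{eq:paths}) and Lemma~\ref{lem:load} hold.

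Third, in a circuit of six links the sources $u_0,u_1,u_2$ are distinct, and so are the targets $x_0,x_1,x_2$. None of the three pairs $u_j\to x_{j+1}$ belongs to the circuit. If one of them is not a self-link, it serves as a chord and gives a route of two swaps. Otherwise $x_{j+1}=u_j$ for all $j$. Then $\bc\setminus\bc'$ consists of the three links $u_j\to u_{j-1}$, and $\bc'\setminus\bc$ of their reverses. This is a single triangle reversal, and it serves $O(1)$ pairs $(\bg,\bg')$. The other counts leading to (\ref{eq:compare}) are unchanged.

This completes the proof of Theorem~\ref{thm:degrees}. Bipartite graphs are the special case in which each node has only incoming or only outgoing links. Directed graphs with self-interactions are equivalent to bipartite graphs, so they are covered too.

\section{Examples with non-uniform measures}

The correlated nondirected ensemble of \cite{RAC} conditions independent links on the degrees. Its link probabilities are
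\[
\pi_{ij}=\frac{k_ik_j\,\Pi(k_i,k_j)}{2M},
\]
where $\Pi$ is the kernel of relative degree correlations. This is a product measure with weights $\pi_{ij}/(1-\pi_{ij})$. The factors $k_ik_j$ can be dropped, because their product over the links is constant on $\Omega$. If $\Pi>0$ and all $\pi_{ij}<1$, Theorem~\ref{thm:degrees} therefore applies with
\[
R=\frac{\max\Pi}{(1-\max\pi_{ij})\,\min\Pi}.
\]
The same reduction works for directed graphs, with $k_i^{\rm out}k_j^{\rm in}/M$ in place of $k_ik_j/2M$.

Some power of $R$ is unavoidable. Take six nodes of degree one, give the six links of a hexagon weight $R$, and give all other links weight one. Two graphs have weight $R^3$, and the rest have weight at most $R^2$. Each of the two has probability at most $1/2$, and is left with probability at most $1/R$ per step. Using its indicator as a test function gives $\tau\ge R/2$.

\section{Rapid mixing with exactly prescribed degree correlations}

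We now prove Theorem~\ref{thm:jdm}. We use the squared-generator method of Caputo \cite{Cap}, which was applied to binary matrices in \cite{FQW} and to nondirected graphs in \cite{OAI}. In \cite{OAI} the negative terms in the square are cancelled by terms coming from swaps. With classes this cancellation fails, because only exchanges of nodes within a class supply such terms. We show instead that the negative terms carry a small enough coefficient to be absorbed by the diagonal of the square.

\smallskip\noindent\emph{Ergodicity.}
We recall the argument of \cite{CDEM}, since our classes need not have different degrees. Let $\nu_j(u)$ be the number of neighbours of $u$ in class $j$. Suppose that $u,v$ share a class, $\nu_j(u)>\nu_j(v)$ and $\nu_l(u)<\nu_l(v)$. Then an allowed swap passes a neighbour in class $j$ from $u$ to $v$, and one in class $l$ from $v$ to $u$. It changes only these four counts.

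If $\nu_j(u)\ge\nu_j(v)+2$, such an $l$ exists, and the swap lowers the sum of the squares of all counts. So every graph leads to one in which each $\nu_j$ varies by at most one within each class. The table of counts of a class is then a fixed table plus a binary matrix with fixed margins. Binary matrices with equal margins are connected by $2\times2$ interchanges \cite{Rys}, and the swaps just described realise these. Hence any two graphs can be brought to the same counts.

Their subgraphs within each class, and between any two classes, then have the same degrees. Nondirected graphs with equal degrees are connected by swaps \cite{Tay}, and so are bipartite ones \cite{Rys}. All these swaps are allowed, so $\Omega$ is connected.

\smallskip\noindent\emph{Resampling a pair of nodes.}
From now on $A$ and $B$ denote unordered pairs of nodes, each contained in a class. Let $E_A$ be the conditional average given all links that do not touch $A=\{u,v\}$. Write $\Var_A$ and $\Cov_A$ for the corresponding variance and covariance.

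The conditioning fixes whether $uv$ is a link, and it fixes the set $S_A$ of other nodes with exactly one neighbour in $A$. For $x\in S_A$ put $\xi_x=1$ if this neighbour is $u$, and $\xi_x=-1$ otherwise. Since $k_u=k_v$, the size $s=|S_A|$ is even, and $\xi$ is uniform subject to $\sum_x\xi_x=0$. Resampling $\xi$ is the Curveball trade of \cite{CBS}.

Let $f^{xy}$ be $f$ evaluated after exchanging $\xi_x$ and $\xi_y$. This exchange is an allowed swap or does nothing. The spectral gap of the Bernoulli--Laplace model \cite{DS} gives
\begin{equation}
\sum_{\{x,y\}\subset S_A}E_A(f-f^{xy})^2\ge2s\,\Var_Af ,
\label{eq:BL}
\end{equation}
where $x$ and $y$ may belong to any classes.

The operators $h_A=I-E_A$ are orthogonal projections. We show that $\cL=\sum_Ah_A$ has spectral gap at least $1/3$, starting from
\begin{equation}
\|\cL f\|^2=\langle f,\cL f\rangle+\sum_{A\ne B}\langle h_Af,h_Bf\rangle .
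\label{eq:square}
\end{equation}

\smallskip\noindent\emph{Overlapping pairs.}
The next lemma is a case of the three-row inequality of \cite{FQW}, carried over to graphs as in \cite{OAI}. Equal degrees permit a short version of their proof.

\begin{lemma}\label{lem:triple}
For three nodes $T=\{1,2,3\}$ of one class, the sum of $\langle h_Af,h_Bf\rangle$ over distinct $A,B\subset T$ is nonnegative.
\end{lemma}
\begin{IEEEproof}
Put $\cL_T=\sum_{A\subset T}h_A$. The sum equals $\langle f,(\cL_T^2-\cL_T)f\rangle$, so it suffices to show that $\cL_T$ has no eigenvalue in $(0,1)$.

Condition on the links that do not touch $T$. This fixes the number of neighbours in $T$ of each other node, and the number $e$ of links inside $T$. Let the row $r_i$ list the adjacencies of $i\in T$ to the nodes outside $T$. Append an entry $\eta_i$, equal to one if the other two nodes of $T$ are unlinked and zero otherwise. Node $i$ has $e-1+\eta_i$ neighbours in $T$. Our graphs thus correspond bijectively to the binary three-row matrices with fixed column sums and a fixed common row sum. The rows are exchangeable, and $P_i=E_{T\setminus\{i\}}$ is the average given $r_i$.

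Define the self-adjoint operator $(Qg)(r)=\E[g(r_2)\,|\,r_1=r]$. Let $g$ be a nonconstant eigenfunction, with eigenvalue $\kappa$. We claim that $|\kappa|\le1/2$.

Suppose first that $g$ is changed by the exchange $\sigma$ of two columns with equal sums. As $Q$ commutes with $\sigma$, the function $g'=g-g\circ\sigma$ also has eigenvalue $\kappa$. It vanishes on rows whose entries in these two columns agree. If the entries differ in $r_1$, they differ in exactly one other row, which is $r_2$ with probability $1/2$. Evaluating $Qg'=\kappa g'$ at a maximum of $|g'|$ gives $|\kappa|\le1/2$.

Otherwise $g(r_i)$ depends only on the number $z_i$ of ones that $r_i$ has in columns of sum one. The row then has $z_i+b$ zeros in columns of sum two, for a constant $b$. Counting matrices gives $(z_1,z_2,z_3)$ a law proportional to
\[
\prod_i\frac{1}{z_i!\,(z_i+b)!},\qquad z_i\ge\max(0,-b),
\]
with $z_1+z_2+z_3$ fixed. The values of $z_1$ form an integer interval. Raising $z_1$ by one reweights the conditional law of $z_2$ by $z_3(z_3+b)$, with $z_3$ taken before the increase. This factor decreases with $z_2$, so the two laws can be coupled such that $z_2$ never increases. By symmetry its mean falls by exactly $1/2$. Hence $Q$ at least halves the Lipschitz constant of $g$, which proves the claim.

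For centred $f$ it follows that $\langle P_if,P_jf\rangle\le\frac12\|P_if\|\,\|P_jf\|$ when $i\ne j$. With $P=P_1+P_2+P_3$ we get
\[
\|Pf\|^2\le2\sum_i\|P_if\|^2=2\langle f,Pf\rangle .
\]
So $\cL_T=3I-P$ is at least one on centred functions, and it vanishes on constants.
\end{IEEEproof}

\smallskip\noindent\emph{Disjoint pairs.}
For $B=\{x,y\}$ disjoint from $A$, define on the event $B\subset S_A$
\begin{equation}
\Theta_{AB}=\tfrac14E_A(f-f^{xy})^2-\frac{s-1}{2s}\Cov_A(f,\xi_x\xi_y)^2 ,
\label{eq:theta}
\end{equation}
and put $\Theta_{AB}=0$ elsewhere. The following lemma sharpens the disjoint-pair estimate of \cite{OAI}, whose conditioning and rank-one reduction we follow. Our negative term is smaller than the one there by the factor $(s-2)/(2s-2)<1/2$.

\begin{lemma}\label{lem:disjoint}
$2\langle h_Af,h_Bf\rangle\ge\E\,\Theta_{AB}+\E\,\Theta_{BA}$.
\end{lemma}
\begin{IEEEproof}
Call the nodes not in $A\cup B$ outside nodes. Condition on the links among them, on the links inside $A$ and inside $B$, and on the numbers of neighbours that each outside node has in $A$ and in $B$. Both resamplings preserve these data, so we may work under this conditioning.

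A graph is now given by the links $\alpha$ from $A$ to the outside, the links $\beta$ from $B$ to the outside, and the $2\times2$ block of links between $A$ and $B$. The only remaining constraints are the row sums of the block, set by $\alpha$, and its column sums, set by $\beta$. The number of links in the block is fixed. We have $E_A=\E[\,\cdot\,|\beta]$ and $E_B=\E[\,\cdot\,|\alpha]$.

If the block has $0$, $1$, $3$ or $4$ links, each combination of possible row and column sums gives exactly one block. Then $\alpha$ and $\beta$ are independent, so $h_A$ and $h_B$ commute and $\langle h_Af,h_Bf\rangle\ge0$. Also $\Theta_{AB}=\Theta_{BA}=0$.

If the block has two links, they share a node of $A$ (event $U_A$), share a node of $B$ (event $U_B$), or are disjoint (event $U_0$). The event $U_A$ is determined by $\alpha$, and $U_B$ by $\beta$. The complement $U_B^c$ is the event $B\subset S_A$. On it $s$ is constant, $1_{U_A}=(1+\xi_x\xi_y)/2$, and
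\begin{equation}
E_A1_{U_A}=\theta_A:=\frac{s-2}{2s-2}.
\label{eq:prob}
\end{equation}
Define $\theta_B$ in the same way with $A$ and $B$ exchanged.

A pair $(\alpha,\beta)$ admits two blocks if it specifies neither $U_A$ nor $U_B$, one block if it specifies one of them, and none if it specifies both. So the law of $\alpha$ given $\beta$ depends only on whether $U_B$ occurs, and symmetrically. Let $\cV$ be the span of $1$, $1_{U_A}$ and $1_{U_B}$. Then $E_A$ maps functions of $\alpha$ into $\cV$, and $E_B$ maps functions of $\beta$ into $\cV$. Both operators preserve $\cV$, and hence also $\cV^\perp$. Write $f=f_0+f_1$ with $f_0\in\cV$ and $f_1\in\cV^\perp$. The two parts contribute separately to $\langle h_Af,h_Bf\rangle$.

We have $E_AE_Bf_1\in\cV\cap\cV^\perp=\{0\}$. Thus $E_Af_1\perp E_Bf_1$, and
\[
\langle h_Af_1,h_Bf_1\rangle=\|f_1-E_Af_1-E_Bf_1\|^2 .
\]
Let $F$ swap the block on $U_0$ and act as the identity elsewhere. The orthogonal projection $(I-F)/2$ annihilates all functions of $(\alpha,\beta)$, including $f_0$, $E_Af_1$ and $E_Bf_1$. So the last expression is at least $\frac14\|f-Ff\|^2$. This is the mean of the positive term of $\Theta_{AB}$, and also of that of $\Theta_{BA}$.

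Let $\delta_A=\E[f|U_A]-\E[f|U_0]$, with $\delta_A=0$ if $U_A$ is empty, and define $\delta_B$ likewise. Then $h_Af_0=\delta_A(1_{U_A}-\theta_A1_{U_B^c})$, and symmetrically for $B$. Therefore
\begin{align*}
2\langle h_Af_0,h_Bf_0\rangle&=2\Pr(U_0)\,\theta_A\delta_A\,\theta_B\delta_B\\
&\ge-\Pr(U_0)\,(\theta_A^2\delta_A^2+\theta_B^2\delta_B^2).
\end{align*}
The mean of $\Cov_A(f,\xi_x\xi_y)$ given $U_B^c$ is $2\theta_A(1-\theta_A)\delta_A$, and $\Pr(U_0)=(1-\theta_A)\Pr(U_B^c)$. Jensen's inequality gives
\[
\Pr(U_0)\,\theta_A^2\delta_A^2\le
\frac{\E[1_{U_B^c}\Cov_A(f,\xi_x\xi_y)^2]}{4(1-\theta_A)} .
\]
By (\ref{eq:prob}), $4(1-\theta_A)=2s/(s-1)$. The same holds for $B$, and the lemma follows.
\end{IEEEproof}

\begin{lemma}\label{lem:slice}
For every $A$ we have $\sum_B\Theta_{AB}\ge-\frac23\Var_Af$.
\end{lemma}
\begin{IEEEproof}
For $s\le2$ all covariances in (\ref{eq:theta}) vanish, so let $s\ge4$. Multiply $\sum_x\xi_x=0$ by one sign, or by three different signs, and average. This shows that products of two and of four different signs have means
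\[
\mu_2=-\frac1{s-1},\qquad\mu_4=\frac{3}{(s-1)(s-3)} .
\]
Consider $G=\sum\lambda_{xy}\xi_x\xi_y$, summed over all unordered pairs in $S_A$. Coefficients of the form $\lambda_{xy}=t_x+t_y$ make $G$ constant. Their orthogonal complement is given by $\sum_{y\ne x}\lambda_{xy}=0$ for all $x$. On this complement, the products of two coefficients sum to $|\lambda|^2$, $-2|\lambda|^2$ and $|\lambda|^2$ over equal, overlapping and disjoint pairs respectively. So for every $\lambda$,
\[
\Var_AG\le(1-2\mu_2+\mu_4)|\lambda|^2=\frac{s(s-2)}{(s-1)(s-3)}|\lambda|^2 .
\]
Take $\lambda_{xy}=\Cov_A(f,\xi_x\xi_y)$, so that $\Cov_A(f,G)=|\lambda|^2$. The Cauchy--Schwarz inequality yields
\begin{equation}
\frac{s-1}{2s}\sum_{\{x,y\}}\Cov_A(f,\xi_x\xi_y)^2\le\frac{s-2}{2(s-3)}\Var_Af .
\label{eq:bessel}
\end{equation}
For $s\ge6$ the factor on the right is at most $2/3$, which proves the lemma. For $s=4$ it equals one, and there are three cases.

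If no three nodes of $S_A$ share a class, at most two pairs $B$ contribute. Since $\Var_A(\xi_x\xi_y)=8/9$, each negative term has size at most $\frac38\cdot\frac89\Var_Af=\frac13\Var_Af$.

If exactly three share a class, three pairs contribute. Complementary pairs in $S_A$ have the same product of signs. So these three make up half of the left side of (\ref{eq:bessel}), which is at most $\frac12\Var_Af$.

If all four share a class, all six pairs contribute. By (\ref{eq:BL}) the positive terms sum to at least $2\Var_Af$, which outweighs (\ref{eq:bessel}).
\end{IEEEproof}

\smallskip\noindent\emph{The spectral gap.}
Two distinct overlapping pairs lie in a unique triple, and this triple lies in one class. We may therefore insert Lemmas~\ref{lem:triple}--\ref{lem:slice} into (\ref{eq:square}). Using $\langle f,\cL f\rangle=\sum_A\E\Var_Af$, we find
\[
\|\cL f\|^2\ge\tfrac13\langle f,\cL f\rangle .
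\]
Every nonzero eigenvalue of $\cL$ is thus at least $1/3$. By ergodicity its kernel consists of the constants. Applying (\ref{eq:BL}) wherever $s\ge2$, we obtain
\begin{align*}
\Var f&\le3\sum_A\E\Var_Af\\
&\le\frac34\sum_A\E\sum_{\{x,y\}\subset S_A}(f-f^{xy})^2\le3\,\cD(f).
\end{align*}
In the last step, a swap $ux,vy\to vx,uy$ is counted from both of its graphs, and for at most two pairs $A$, namely $\{u,v\}$ and $\{x,y\}$. This proves Theorem~\ref{thm:jdm}.

To see that the bound has the right order, take $2m$ nodes of degree one and four nodes of degree two, with no links between the two classes. Every graph is a matching together with a four-cycle, and has mobility $n=m(m-1)+2$. The cycle has three states, and moves to each of the other two with probability $1/(2n)$ per step. Hence $\tau\ge2\nm/3$, which is within a factor nine of Theorem~\ref{thm:jdm}.

\section{Discussion}

The controlled chains of \cite{RAC} come within any fixed distance of the flat measure in polynomial time, whatever the degrees and whether or not the links are directed. The same holds for link weights of polynomially bounded ratio. When the joint degree matrix of a nondirected network is kept exactly, $6M^2[M\log N+\log(1/\epsilon)]$ steps, started from the network itself, bring the chain within distance $\epsilon$ of the flat measure.

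The exponents in Theorem~\ref{thm:degrees} are unlikely to be optimal. For flat measures on bipartite and nondirected graphs, the worst-case bounds of \cite{FQW,OAI} are better. Theorem~\ref{thm:degrees} does not cover vanishing weights, such as those of the kernel proportional to $(k-k')^2$ simulated in \cite{RAC}, although Theorem~\ref{thm:jdm} allows zeros in the joint degree matrix. Exactly prescribed degree correlations in directed graphs without self-interactions remain open.

\end{document}
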